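\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{citethm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Cob}{\mathsf{Cob}}
\newcommand{\Span}{\mathsf{Span}}
\newcommand{\BB}{\mathbb B}
\newcommand{\Bres}{\mathbb B^{\mathrm{res}}}
\newcommand{\Bor}{\mathbb B^{\mathrm{or}}}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
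\newcommand{\fH}{\widetilde{\mathscr H}}
\newcommand{\fX}{\widetilde{\mathscr X}}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title{Filtered Khovanov spectra and coherent functoriality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the Bar-Natan deformation to the Khovanov spectra of tangles, and prove that these spectra are homotopy coherently functorial under oriented cobordisms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
Khovanov associated to a $(2m,2n)$-tangle a complex of bimodules over his arc algebras \cite{Kh02}. Cobordisms act on these complexes up to sign and homotopy \cite{Jac,Kh06,BN}, and the sign can be removed in several ways \cite{Cap,CMW,Bla,SanoFix}.

For links, Khovanov homology has a stable homotopy refinement \cite{LS,HKK}. Lawson-Lipshitz-Sarkar extended it to tangles \cite{LLS}. They built spectral categories $\mathscr H^n$ and bimodules $\mathscr X(T)$, and proved that the equivalence class of $\mathscr X(T)$ is an isotopy invariant and that gluing corresponds to the derived tensor product. Later they showed that a cobordism induces a homotopy class of maps, well defined up to sign \cite{LLSfun}.

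Two things are missing from this picture. First, cobordisms form spaces, and these theorems see only their path components. There is a coherent theory for braids and Soergel bimodules \cite{LMRSW}, but we know of no coherent version of the cobordism maps in the literature, even for chain complexes. Second, the filtered deformations of Lee and Bar-Natan \cite{Lee,BN} have had no filtered spectral refinement. Sano constructed a spectrum for the Bar-Natan complex of a link. He conjectured that it carries a quantum filtration whose layers are the Khovanov spectra \cite[Conjectures 1 and 2]{SanoBN}.

This paper supplies both, and uses the second to obtain the first. A sufficiently small cobordism determines its map up to a unit. For complexes the unit is a sign, which Blanchet and Sano control by means of Lee's theory. For spectra it ranges over the space $GL_1(\Sph)$, and we control it with a spectral form of Lee's generators.

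\begin{remark}
A different strengthening was conjectured in \cite{LLS}, namely that $\THH(\mathscr X(T))$ is an invariant of links in $S^1\times S^2$. Stoffregen-Willis disproved it \cite{SW}.
\end{remark}

\subsection{Statement of results}
A \emph{diagram} is an oriented $(2m,2n)$-tangle in $[0,1]^2\times\RR$ whose projection to $[0,1]^2$ is generic. Fix the orientations at the endpoints. Let $\Cob(m,n)$ be the $\infty$-category whose objects are diagrams and whose morphisms are smooth, compact, oriented cobordisms
\[
\Sigma\subset[0,1]^2\times\RR\times[0,\tau],\qquad \tau>0,
\]
which are products near the boundary. The morphism spaces have the usual $C^\infty$ topology, and composition is concatenation. Closed components are allowed.

\begin{theorem}\label{thm:filtered}
There are filtered spectral categories $\fH^n$, and for each diagram $T$ a filtered $(\fH^m,\fH^n)$-bimodule $\fX(T)$, with the following properties.
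\begin{enumerate}
\item Their associated graded objects are equivalent to the categories $\mathscr H^n$ and bimodules $\mathscr X(T)$ of \cite{LLS}.
\item Their singular chains are filtered quasi-isomorphic to the Bar-Natan deformations of Khovanov's arc algebras and tangle complexes.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:coherent}
The assignment $T\mapsto\fX(T)$ extends to a functor of $\infty$-categories from $\Cob(m,n)$ to filtered $(\fH^m,\fH^n)$-bimodules. A cobordism $\Sigma$ acts with degree $m+n-\chi(\Sigma)$, and on homology it induces Bar-Natan's map up to sign.
\end{theorem}

\begin{theorem}\label{thm:gluing}
There is an equivalence
\[
\fX(T_1)\otimes^{\mathbb L}_{\fH^n}\fX(T_2)\simeq\fX(T_1T_2)
\]
of functors on $\Cob(m,n)\times\Cob(n,p)$.
\end{theorem}

Passing to associated graded objects, Theorems \ref{thm:coherent} and \ref{thm:gluing} hold for the bimodules $\mathscr X(T)$ themselves. The functor has no sign ambiguity and no higher one. In particular the Khovanov spectra form a local system on the space of oriented tangles. For links, Theorem \ref{thm:filtered} proves Sano's two conjectures up to stable equivalence (Section \ref{sec:apps}).

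We treat oriented cobordisms in $\RR^3\times[0,\tau]$. We make no claim about non-orientable cobordisms, which \cite{LLSfun} allows, or about isotopies in $S^3\times[0,\tau]$. We compare our maps with those of \cite{LLSfun} only on homology.

The construction has four steps.
\begin{enumerate}
\item To a surface in a punctured ball, with boundary circles labeled $1$ or $X$, we associate a space of cohomology classes. These spaces categorify the Bar-Natan field theory. Topological Hochschild homology turns them into a filtered spectral field theory, whose associated graded is that of Hu-Kriz-Kriz (Section \ref{sec:flat}).
\item Taking cones at crossings gives an algebra over an operad of surfaces with double arcs. It contains the bimodules and the spectra of maps between them (Section \ref{sec:tangles}).
\item For a diagram of an unlink, the bottom of the filtration is a sphere, and it projects isomorphically to Lee's generator. This gives a canonical generator, compatible with composition (Section \ref{sec:idem}).
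\item We enclose the singularities of the projection of a cobordism in small balls and compose the canonical generators. The space of choices is contractible (Sections \ref{sec:balls} and \ref{sec:functor}).
\end{enumerate}
The operad in step (2) is modeled on the lasagna operad of \cite{MWW}. Using the rigidity of small tangles to prove functoriality is the idea of \cite{Kh06,BN,LLSfun}, and the splitting by idempotents follows \cite{Lee,BNM}.

\section{Background}

\subsection{Gradings and the Bar-Natan deformation}\label{sec:BN}
Let $V=\ZZ[X]/(X^2-X)$, with counit $\epsilon(1)=0$, $\epsilon(X)=1$. Following \cite{LLS}, set $q(1)=-1$ and $q(X)=1$. The \emph{Bar-Natan complex} of an oriented link diagram is the cube of resolutions for $V$. The vertex $v$ has homological grading $N_--|v|$, and its quantum grading is shifted by $2N_--N_+-|v|$.

The generators with $q\le j$ span a subcomplex $F_j$, and the associated graded complex is Khovanov's. Reidemeister moves induce filtered homotopy equivalences. These commute with multiplication by $X$ at any point outside the disk of the move \cite{BN}.

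We need two evaluations. A closed connected surface of genus $g$ with $p$ dots has value
\begin{equation}\label{eq:closed}
\epsilon\bigl(X^p(2X-1)^g\bigr)=\begin{cases}1&p>0,\\ 1-(-1)^g&p=0.\end{cases}
\end{equation}
In the basis of idempotents $X$ and $1-X$, the map of a surface is a sum over the ways of assigning an idempotent to each component. Each assignment contributes $\pm1$ to the corresponding matrix entry.

A filtered spectrum is a sequence $\cdots\to F_jM\to F_{j+1}M\to\cdots$. A map of degree $d$ sends $F_j$ to $F_{j+d}$, and $\{d\}$ denotes an upward shift of the filtration.

\subsection{Higher algebra}
Operads are colored and symmetric, and we regard them as $\infty$-operads \cite{HA}. We write $\cO^\otimes$ for the category of operators of $\cO$, and $\Sp$ for the $\infty$-category of spectra.

\begin{citethm}[{Day convolution; \cite[\S3]{NS}, \cite[\S3]{LNP}}]\label{thm:Day}
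Let $\cT\to\cO$ be a map of operads. Write $\cT_b$ for the fiber over an object $b$, and $K_f(x;y)$ for the space of operations from a tuple $x$ to $y$ lying over $f$. Suppose that for all composable $f,f_1,\dots,f_k$, composition induces an equivalence from the homotopy coend
\[
\int^{y_1,\dots,y_k}K_f(y_1,\dots,y_k;z)\times\prod_iK_{f_i}(x_i;y_i)
\]
to $K_{f\circ(f_1,\dots,f_k)}(x_1,\dots,x_k;z)$. Then the categories $\Fun(\cT_b,\Sp)$ form an $\cO$-algebra in presentable stable $\infty$-categories, in which $f$ acts by the coend with $K_f$. Restriction along a map of such operads over $\cO$ is lax monoidal.
\end{citethm}

\begin{citethm}[Rectification; \cite{PS}]\label{thm:rect}
Every algebra in $\Sp$ over a simplicial operad is equivalent to a strict algebra in symmetric spectra. A weak equivalence of operads in symmetric spectra induces a Quillen equivalence between their categories of algebras.
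\end{citethm}

We also use the following three facts.
\begin{itemize}
\item On small, idempotent complete stable $\infty$-categories, $\THH$ is symmetric monoidal and takes exact sequences to cofiber sequences \cite{BM,BGT}.
\item The Burnside category $\Span$ of finite sets and correspondences is the initial semiadditive symmetric monoidal $\infty$-category \cite{Harpaz}. So there is a unique symmetric monoidal functor $\Span\to\Sp$ preserving sums. The $K$-theory functor used in \cite{LLS} is a model for it.
\item A functor of non-unital $\infty$-categories between $\infty$-categories which takes identities to identities, up to homotopy, is a functor \cite{Haugseng}.
\end{itemize}

\section{The invariant of flat surfaces}\label{sec:flat}

\subsection{A supply of shells}

\begin{definition}
A \emph{shell} $b$ is an oriented $2$-sphere containing a generically immersed closed $1$-manifold. Each crossing has a direction (\emph{in} or \emph{out}), a sign, and a numbering of its two smoothings by $0$ and $1$. The crossings cut the $1$-manifold into \emph{edges}.

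Let $L(b)$ be the link diagram whose $0$-smoothings are the given ones at the out-crossings and the opposite ones at the in-crossings.
\end{definition}

\begin{definition}
An \emph{operation} $f$ from shells $b_1,\dots,b_k$ to a shell $b$ consists of the following.
\begin{enumerate}
\item An oriented $3$-ball with $k$ disjoint open balls removed, denoted $M$. Its outer boundary is identified with $b$, and the boundaries of the removed balls with the $b_i$.
\item A compact surface $F$, properly immersed in $M$ and bounded by the given curves, whose only singularities are transverse double arcs. Each arc carries a direction, a sign and a numbering of its smoothings, restricting to the given data at its ends. Here ``out'' means pointing out of the ball bounded by the shell.
\end{enumerate}
We require that the double arcs form no directed cycle through the removed balls. The double arcs cut $F$ into \emph{regions}. A \emph{dotted} operation is an operation together with a set of regions.
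\end{definition}

An isomorphism of operations is an isotopy class of diffeomorphisms rel boundary preserving the data. Gluing balls into holes gives an operad $\BB$ enriched in groupoids. The condition on cycles is preserved, because a cycle in a composite either lies in one inner operation or projects to a cycle in the outer one. In a composite of dotted operations, a region is dotted if some part of it is. We make gluing strictly associative by remembering the tree of gluings, as in \cite[\S2.4]{LLS}, and pass to nerves.

A \emph{filtered algebra} over $\BB$ is an algebra over the operad with objects $(b,j)$, $j\in\ZZ\cup\{\infty\}$, in which $f$ is an operation from the $(b_i,j_i)$ to $(b,j)$ when $j\ge\sum j_i-\chi(F)$. Dotted operations are included when $j=\infty$. We write $F_jA(b)$ for the values of such an algebra.

A \emph{resolution} $v$ of a shell chooses a smoothing at each crossing. Suppose all the shells of $f$ are given resolutions which weakly increase along each double arc. Smooth $F$ along the arcs, inserting a saddle on each arc where the resolution increases. This gives an embedded surface $\Sigma_f\subset M$, and we call a component dotted if it contains a dotted region. These data form an operad $\Bres$ with objects $(b,v)$. Filtered algebras over it are defined in the same way.

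A \emph{labeling} $x$ of $(b,v)$ assigns $1$ or $X$ to each circle of the resolution. Put $n_c=-1$ at positive crossings and $n_c=2$ at negative ones, and set
\[
q(x)=\#X-\#1+\sum_{c\text{ out}}(n_c-v_c)-\sum_{c\text{ in}}(n_c-v_c).
\]
Given labelings $x=(x_1,\dots,x_k)$ of the inputs of $f$ and $y$ of its output, call a circle of $\partial\Sigma_f$ \emph{pinned} if it is an input labeled $X$ or an output labeled $1$. Let $g_c$ be the genus of a component $c$ of $\Sigma_f$, and $p_c$ its number of pinned circles. Each saddle lowers the Euler characteristic by one, so
\begin{equation}\label{eq:defect}
q(y)-\sum_iq(x_i)+\chi(F)=2\sum_c(1-g_c-p_c).
\end{equation}

\subsection{A survey of summits}
Fix $\Sigma=\Sigma_f$. Let
\[
C(\Sigma)=H^1(\Sigma,\partial\Sigma;\RR)=\bigoplus_cC(c),
\]
and let $\delta\colon\RR^{\pi_0\partial\Sigma}\to C(\Sigma)$ be the coboundary. If $\Sigma$ is glued from $\Sigma_1$ and $\Sigma_2$, extension by zero gives a \emph{sum map} $C(\Sigma_1)\oplus C(\Sigma_2)\to C(\Sigma)$.

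Orient $\Sigma$ and identify $C(\Sigma)$ with $H_1(\Sigma;\RR)$. Let $Q(w)=\pm\lk(w,w^+)$, where $w^+$ is a normal push-off. The sign is universal, and is fixed in Proposition \ref{prop:A}. Reorienting a component $c$ changes $Q$ by the automorphism $-1$ of $C(c)$, which affects none of the definitions below.

The image of $\delta$ is spanned by the boundary circles, so it lies in the radical of $Q$. Thus $Q$ descends to the closed surface $\bar\Sigma\subset S^3$ obtained by capping with disks outside $M$. Cycles separated by a sphere do not link, so $Q(w_1+w_2)=Q(w_1)+Q(w_2)$ under the sum map.

Call a subspace $\Lambda=\bigoplus_c\Lambda_c$ \emph{admissible} if it contains $\im\delta$, each $\Lambda_c/\im\delta$ has dimension $g_c$, and $Q\ge0$ on $\Lambda$.

\begin{lemma}\label{lem:Lagr}
Admissible subspaces exist, and the sum map takes a sum of admissible subspaces onto an admissible subspace. There is a subspace $N=\bigoplus_cN_c$, with $\dim N_c=g_c$, on which $Q$ is negative definite.
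\end{lemma}

\begin{proof}
Choose a point at infinity off $\bar\Sigma$, and let $B$ be the bilinear form of $Q$. Write $H_1(\bar c)=U_c\oplus V_c$, where $U_c$ consists of the classes bounding inside $\bar c$ and $V_c$ of those bounding outside. By Alexander duality, $Q$ vanishes on $U_c$ and $V_c$, and $B$ pairs them perfectly. For $c'\ne c$, we have $B(U_c,H_1(\bar c'))=0$ unless $\bar c'$ lies inside $\bar c$. So $Q$ vanishes on $\bigoplus U_c$, whose preimage is admissible.

Choose maps $J_c\colon V_c\to U_c$ with $B(J_cv,v)$ positive definite. Let $N_c$ be a lift of $\{v-\lambda_cJ_cv\}$. On $N$ the form is
\[
Q\Bigl(\sum_c v_c\Bigr)-2\sum_c\lambda_cB(J_cv_c,v_c)-2\sum_{c'\text{ inside }c}\lambda_cB(J_cv_c,v_{c'}).
\]
This is negative definite if the $\lambda_c$ are large and grow fast enough from the outer components to the inner ones.

Finally, consider the image of a sum of admissible subspaces. It splits over the components and contains $\im\delta$, and $Q\ge0$ on it. On a component $c$, its dimension modulo $\im\delta$ is the sum of the genera of the pieces plus the first Betti number of the gluing graph. This is $g_c$.
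\end{proof}

\begin{definition}
Let $w=(w_c)\in C(\Sigma)$. A boundary circle of $c$ is a \emph{summit} of $w$ if $c$ is undotted, $w_c=\delta\phi$, and $\phi$ attains its maximum over $\pi_0\partial c$ on that circle. The class $w$ is \emph{good} if every summit is pinned and $w_c\ne0$ on every closed undotted component.

Let $K^\circ_f(x;y)$ be the space of good classes $w$ such that $Q\ge0$ on the span of the $w_c$.
\end{definition}

\begin{lemma}\label{lem:type}
For any admissible $\Lambda$, the space $K^\circ_f(x;y)$ deformation retracts to the set of good classes in $\Lambda$. Consequently
\[
K^\circ_f(x;y)\simeq\prod_{c}S^{g_c-1},
\]
where $c$ runs over the undotted components with $p_c=0$, and $S^{-1}=\emptyset$.
\end{lemma}

\begin{proof}
We have $C(c)=\Lambda_c\oplus N_c$. Write $w_c=l_c+n_c$, and deform it to $l_c+sn_c$ for $0\le s\le1$. For any scalars $t_c$, the function $s\mapsto Q(\sum t_c(l_c+sn_c))$ is concave, and it is non-negative at $s=0$ and $s=1$. So the condition on $Q$ is preserved.

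If $n_c\ne0$ then $l_c\notin\im\delta$, since otherwise $Q(w_c)=Q(n_c)<0$. So in this case $l_c+sn_c$ never lies in $\im\delta$. Hence goodness is preserved too.

The good classes in $\Lambda$ form a product over the components. If $c$ is dotted, the factor is $\Lambda_c$. If $c$ is undotted and $p_c=0$, it is $\Lambda_c\setminus\im\delta\simeq S^{g_c-1}$. If $p_c>0$, let $e$ be $\delta$ of the indicator function of the pinned circles. Adding a positive multiple of $e$ preserves goodness, and adding a large multiple makes any compact set good. So this factor is contractible.
\end{proof}

Next we study gluing. Cut $\Sigma$ along a set $\Gamma$ of circles, and suppose that a component of $\Sigma$ is dotted exactly when one of its pieces is. Let $U(\Gamma)$ be the open set of classes on the cut surface such that
\begin{itemize}
\item no circle of $\Gamma$ is a summit from both sides,
\item every summit in $\partial\Sigma$ is pinned, and
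\item the class is nonzero on each closed undotted piece.
\end{itemize}
Thus $U(\emptyset)$ is the set of good classes.

\begin{lemma}\label{lem:erase}
Let $\gamma\in\Gamma$, and let $\sigma$ be the sum map for regluing along $\gamma$. Then $\sigma$ maps $U(\Gamma)$ onto $U(\Gamma\setminus\gamma)\cap\im\sigma$, with convex fibers.
\end{lemma}

\begin{proof}
Fix $w'\in\im\sigma$. Its preimages are $w_t=w+t\,\delta(1_\gamma)$ for $t\in\RR$, where $1_\gamma$ equals $1$ on both copies of $\gamma$.

Consider the reglued piece. If it is dotted, or if $w'\notin\im\delta$ on it, put $\mu=+\infty$. Otherwise write $w'=\delta\phi$ there, and let $\mu$ be the maximum of $\phi$, or $-\infty$ if the piece is closed. In this case, normalize $t$ so that $w_t$ is the coboundary of the function extending $\phi$ by $t$ on $\gamma$.

In every case, $\gamma$ is a summit of $w_t$ from both sides exactly when $t\ge\mu$. For $t<\mu$, the set of summits other than $\gamma$ shrinks as $t$ increases. For $t$ close to $\mu$ it is the set of summits of $w'$. Also $\mu=-\infty$ exactly when the reglued piece is closed and undotted and $w'$ vanishes on it. So $\{t\mid w_t\in U(\Gamma)\}$ is an interval, and it is nonempty exactly when $w'\in U(\Gamma\setminus\gamma)$.
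\end{proof}

To have identities we enlarge $K^\circ$ slightly. Let $K_f(x;y)$ be defined like $K^\circ_f(x;y)$, except that we also allow $w_c=0$ when $c$ is an annulus joining an input to the output and $p_c>0$. This at most replaces some open half-lines by closed ones, so $K^\circ_f\subset K_f$ is an equivalence.

\begin{proposition}\label{prop:T}
Under the sum maps, the spaces $K_f(x;y)$ form an operad $\cT$ over the dotted version of $\Bres$. The fiber $\cT_{(b,v)}$ is equivalent to the cube of labelings, with morphisms changing $X$'s to $1$'s. The hypothesis of Theorem \ref{thm:Day} holds.
\end{proposition}

\begin{proof}
Let $\Sigma$ be glued from an inner surface $\Sigma_1$ and an outer surface $\Sigma_2$, along a set $\Gamma$ of labeled circles. Each circle of $\Gamma$ is pinned on exactly one side. So a pair of good classes lies in $U(\Gamma)$, and its sum is good by Lemma \ref{lem:erase}. The condition on $Q$ is preserved because $Q$ is additive.

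Now suppose some annuli carry the class zero. If two of them are glued to each other, the result is another such annulus. Otherwise collapse each of them. This replaces a boundary circle of the adjacent piece by a boundary circle of $\Sigma$, which is pinned if the old one was, so the previous argument applies.

Addition is associative and natural for isomorphisms of operations, and the zero classes on cylinders are identities. So $\cT$ is an operad. An annulus has no pinned circle exactly when its input is $1$ and its output is $X$, which gives the description of the fibers.

To compute the coend, choose admissible subspaces $\Lambda_1$ and $\Lambda_2$, and let $\Lambda$ be the image of their sum. By Lemmas \ref{lem:Lagr} and \ref{lem:type}, we may replace all the spaces by the sets of good classes in these subspaces. The coend is then a homotopy colimit over the twisted arrow poset of the cube. An element of this poset declares each circle of $\Gamma$ to be pinned on the inner side only, on the outer side only, or on neither side. The corresponding term is an open subset of $\Lambda_1\oplus\Lambda_2$, and the maps are inclusions.

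The union of these open sets is $U(\Gamma)\cap(\Lambda_1\oplus\Lambda_2)$. Given a point of the union, the terms containing it form a product over $\Gamma$. A circle which is a summit from one side contributes a point, and any other circle contributes the contractible poset $\bullet\leftarrow\bullet\to\bullet$. So the homotopy colimit is the union \cite[Theorem A.3.1]{HA}.

Finally, reglue the circles one at a time. The subspace $\Lambda_1\oplus\Lambda_2$ contains the kernel of the sum map. So by Lemma \ref{lem:erase}, each step restricts to a surjective linear map of open sets with convex fibers, which is a homotopy equivalence. The last set is the set of good classes in $\Lambda$.
\end{proof}

\begin{remark}
In genus $0$ the spaces $K_f$ are empty or contractible, and express the fact that the two-element Boolean algebra is a Frobenius object among profunctors; compare \cite{Street}. The form $Q$ plays the role of the ladybug matching.
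\end{remark}

\subsection{A tower of traces}

\begin{proposition}\label{prop:A}
There is a filtered algebra $A$ over $\Bres$ with the following properties.
\begin{enumerate}
\item $F_jA(b,v)$ is a wedge of copies of $\Sph$, indexed by the labelings with $q\le j$.
\item On homology, $f$ acts by the map of $\Sigma_f$ for the Frobenius algebra $V$, and a dot acts by $X$.
\item On the cobordisms used in \cite{LLS}, the associated graded algebra is the Khovanov-Burnside functor of \cite{HKK} and \cite[\S2.11]{LLS}, followed by $\Span\to\Sp$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:Day} to $\cT$. Let $\cC_j(b,v)$ be the category of functors from the cube of labelings to finite spectra which vanish on labelings with $q>j$. It is generated by the corepresentable functors $P_x$ with $q(x)\le j$.

The operation $f$ takes $(P_{x_1},\dots,P_{x_k})$ to $\Sigma^\infty_+K_f(x;-)$, whose values are finite. If $f$ is undotted and $K_f(x;y)\ne\emptyset$, then every $g_c+p_c\ge1$ by Lemma \ref{lem:type}. So $q(y)\le\sum q(x_i)-\chi(F)$ by \eqref{eq:defect}. Hence the $\cC_j$ form a filtered algebra of stable categories. Define
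\[
F_jA=\THH(\cC_j).
\]

Restriction identifies $\cC_j/\cC_{j-1}$ with a product of copies of the category of finite spectra, one for each labeling with $q=j$. This proves (1), and shows that $K_0(\cC_j)\to\pi_0F_jA$ is an isomorphism.

Identify $[P_x]$ with the monomial $x$. Let $y^*$ be obtained from $y$ by exchanging $1$ and $X$. The Euler characteristic of $P_x(y)$ is $\epsilon(xy^*)$, and these numbers determine a class in $K_0$. By Lemma \ref{lem:type} and \eqref{eq:closed}, $\chi(K_f(x;y))$ is the value of $\bar\Sigma_f$ with a dot for each pinned circle and each dotted component. This proves (2).

For (3), call an undotted operation of $\cT$ \emph{tight} if both sides of \eqref{eq:defect} vanish. The left side is non-positive and additive under composition. So the tight operations form a suboperad $\cT^0$ with discrete fibers, and the coend for a tight composite has only tight terms.

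For a tight operation, each component has $(g_c,p_c)=(0,1)$ or $(1,0)$. So $K_f(x;y)$ is equivalent to a finite set, with a factor of two elements for each genus $1$ component. Therefore $\cT^0$ is classified by a map from $\Bres$ to $\Span$.

Restriction to $\cT^0$ identifies the quotients $\cC_j/\cC_{j-1}$, as an algebra, with the Day convolution for $\cT^0$. Indeed, restriction is lax monoidal, and its structure maps are equivalences on the generators $P_x$. So the associated graded of $A$ is the composite of $\Bres\to\Span$ with a symmetric monoidal, sum-preserving functor to $\Sp$, and there is only one such functor.

It remains to compare the two maps to $\Span$. They agree on objects and on components of genus other than $1$. Orient $\Sigma$ as the boundary of the black region in the checkerboard coloring, and let $c$ have genus $1$. The form $Q$ on $H_1(\bar c;\RR)$ has two null lines, consisting of the classes which bound on the black side and on the white side. Our two-element set is the set of components of $\{Q\ge0\}\setminus0$. Each component contains one ray of each null line. The rays of the white-bounding line correspond to the generators of the first homology of the black side, which form the set used in \cite{LLS}. This bijection is natural for isotopies and for gluing on pieces of genus $0$.

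Suppose that $c$ is instead glued from pieces of genus $0$. Each piece has one pinned circle, which is its summit. Direct the cycle in the gluing graph so that it leaves each piece through its pinned circle. The sum class is positive on this cycle. So, with the appropriate sign convention for Poincar\'e duality, it is a positive multiple of $[\gamma]$. Here $\gamma$ is a non-separating gluing circle labeled $1$, oriented as the boundary of the black region in its level.

If $\gamma$ bounds on the white side, both rules select $[\gamma]$. If $\gamma$ bounds on the black side, the rule of \cite{LLS} selects the white-bounding class $D$ with $D\cdot\gamma=1$. Our rule selects the one with $B(D,\gamma)>0$. Now $2B(D,\gamma)=\pm D\cdot\gamma$ with a universal sign, and we fix the sign of $Q$ to make it positive. Then the rules agree.
\end{proof}

\section{From surfaces to tangles}\label{sec:tangles}

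\subsection{Cones at crossings}
By Theorem \ref{thm:rect}, we may take $A$ to be a fibrant strict algebra in symmetric spectra. Pass to geometric realizations. The values are semistable, so finite homotopy limits and colimits can be formed levelwise.

Write a resolution of $b$ as $(u,v)$, where $u$ resolves the in-crossings and $v$ the out-crossings. Inserting saddles in the identity operation makes $F_jA(b,u,v)$ a strict functor, contravariant in $u$ and covariant in $v$.

Let $W(1)=S^0$, and let $W(0)=[0,1]$, based at $0$. The inclusion $W(1)\to W(0)$ makes $W$ a contravariant functor on $\{0\to1\}$. Put $W(v)=\bigwedge_cW(v_c)$, and define
\begin{equation}\label{eq:H}
F_jH(b)=\Nat_u\Bigl(W(u),\ \int^vW(v)\wedge F_jA(b,u,v)\Bigr).
\end{equation}
The coend is the iterated mapping cone over the out-crossings. The spectrum of natural transformations is the iterated homotopy fiber over the in-crossings.

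\begin{lemma}\label{lem:H}
The spectra $F_jH(b)$ form a filtered algebra over $\BB$. The chains on this algebra are equivalent to the algebra of complexes given by the same formula, with $H_0A$ in place of $A$ and cellular chains in place of $W$. In particular, the chains on $H(b)$ are the Bar-Natan complex of $L(b)$, up to shifts, and dots act by $X$.
\end{lemma}

\begin{proof}
We describe the action of $f$ on points. The description uses only evaluation and smash products, so it makes sense for spectra.

Let $\phi_i\in H(b_i)$, and take a point of $W(u)$. This assigns a resolution, and a point of the corresponding space $W(0)$ or $W(1)$, to each double arc starting on the outer shell. Order the inner balls compatibly with the directions of the arcs. When we reach the $i$th ball, all arcs entering it have such data. Applying $\phi_i$ and choosing a representative in the coend gives such data on the arcs leaving it, together with a point $a_i$ of $A$.

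At the end every arc has a resolution, and we apply the corresponding operation of $A$ to $(a_1,\dots,a_k)$. Together with the data on the arcs ending on the outer shell, this gives a point of the coend for $b$.

Changing a representative moves a saddle across the start of an arc. If the arc ends on an inner ball, naturality of the corresponding $\phi_j$ moves the saddle across the end of the arc. If it ends on the outer shell, the coend relation for $b$ does so. In $\Bres$ the position of a saddle along an arc is not recorded, so the result is unchanged. The same argument shows that the result is natural in $u$. It does not depend on the ordering, because balls which are not joined by an arc use different factors. Associativity follows from associativity for $A$.

The chains on $A$ have homology only in degree $0$. So by truncation they are equivalent to $H_0A$ as an algebra, as in \cite[\S4.1]{LLS}. Formula \eqref{eq:H} and its operations commute with passing to chains, since only finite limits and colimits occur. At an in-crossing the cube runs from smoothing $1$ to smoothing $0$, which matches the definition of $L(b)$.
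\end{proof}

\subsection{Construction of the filtered bimodules}\label{sec:bimod}
We use three kinds of shells, each drawn on the boundary of a rectangular box. Here $a,a',a''$ are crossingless matchings.
\begin{itemize}
\item The shell $[a\overline{a'}]$ has $a$ on the left face and $\overline{a'}$ on the right face, joined by parallel arcs across the top.
\item The shell $[aT\overline{a'}]$ is the same, but has the diagram $T$ on top. All its crossings are out.
\item The shell $\langle T,T'\rangle$ has $T$ on the bottom, with crossings in, and $T'$ on top, with crossings out. Vertical arcs join their endpoints.
\end{itemize}
Crossings carry their usual signs and smoothings.

Stacking boxes vertically or side by side along matching faces, and filling the gaps with product surfaces, gives operations in $\BB$. For instance, there are operations
\begin{align*}
[a\overline{a'}],\ [a'T\overline{a''}]&\longrightarrow[aT\overline{a''}],\\
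[aT\overline{a'}],\ \langle T,T'\rangle&\longrightarrow[aT'\overline{a'}],\\
\langle T,T'\rangle,\ \langle T',T''\rangle&\longrightarrow\langle T,T''\rangle.
\end{align*}
Product surfaces with no holes give units. The packings of boxes which realize a given composite form a contractible space. So the associativity, unit and interchange laws hold coherently.

For a $(2m,2n)$-diagram $T$ with $N_+$ positive crossings, define
\[
\fH^n(a,a')=H([a\overline{a'}])\{n\},\qquad
\fX(T)(a,a')=\Sigma^{-N_+}H([aT\overline{a'}])\{n\}.
\]
The operations above make $\fH^n$ a filtered spectral category and $\fX(T)$ a bimodule. They also make the spectra $H\langle T,T'\rangle\{m+n\}$ the morphisms of a category, which acts on the unshifted bimodules by bimodule maps.

\begin{proof}[Proof of Theorem \ref{thm:filtered}]
After resolving the crossings, the side-by-side operations and their units are the multi-merge and birth cobordisms of \cite{LLS}. There, $\mathscr H^n$ and $\mathscr X(T)$ are obtained in three steps: apply the Khovanov-Burnside functor to these cobordisms and the saddles, map to spectra, and take iterated mapping cones desuspended $N_+$ times. So (1) follows from Proposition \ref{prop:A}(3) and \eqref{eq:H}. Part (2) follows from Lemma \ref{lem:H}.
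\end{proof}

\section{Coherent functoriality}

\subsection{An inventory of idempotents}\label{sec:idem}
A \emph{coloring} of a shell is a function from its edges to $\{0,1\}$. A coloring of an operation is such a function on its regions. A coloring \emph{alternates} at a crossing, or along a double arc, if opposite edges or regions have different values. In that case exactly one smoothing joins edges of equal value.

An \emph{orientation} of a shell is a coloring which alternates everywhere, and for which this smoothing is the $0$-smoothing exactly at the positive crossings. An orientation of an operation is a coloring which restricts to an orientation on each shell. Oriented shells and operations form an operad $\Bor$.

Given a checkerboard coloring of the sphere, alternating colorings correspond to orientations of $L(b)$: an edge has value $1$ when black is on its left. For an oriented shell, $q$ is the standard quantum grading of $L(b)$. At an in-crossing this is because both the sign and the numbering are reversed in $L(b)$.

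\begin{definition}
An oriented shell $b$ is \emph{elementary} if $L(b)$ is an unlink. We write $k(b)$ for its number of components. An oriented operation between elementary shells is \emph{elementary} if capping the input circles of $F$ with disks produces a disjoint union of disks. These form a suboperad $\EE\subset\Bor$.
\end{definition}

For an elementary operation, $k(b)=\sum k(b_i)+\chi(F)$. So the spectra $F_{-k(b)}H(b)$ form an $\EE$-algebra.

\begin{proposition}\label{prop:E}
There is an algebra $E$ over $\Bor$ with the following properties.
\begin{enumerate}
\item $E(b)$ is a sphere. Its dimension is the number of positive out-crossings minus the number of positive in-crossings.
\item Every operation acts by an equivalence $\bigwedge_iE(b_i)\to E(b)$.
\item There is an equivalence of $\EE$-algebras $F_{-k(b)}H(b)\simeq E(b)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: strict idempotents.} Let $\BB^\Pi$ be the operad in symmetric spectra obtained from $\BB$ by placing over each operation $f$ the product $\prod_\lambda\Sph$, where $\lambda$ runs over the colorings of $f$. Composition is given by restricting colorings and multiplying. A set of colorings has an indicator map $\Sph\to\prod_\lambda\Sph$.

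Send a set of dotted regions to the indicator of the colorings which equal $1$ on those regions. This is a map of operads from the suspension spectrum of dotted $\BB$ to $\BB^\Pi$. It is an equivalence, because the matrix of the containment relation on subsets is unitriangular. By Theorem \ref{thm:rect}, $F_\infty H$ is equivalent to a strict $\BB^\Pi$-algebra $G$.

Write $f_\lambda$ for the action of the indicator of $\lambda$. The undotted operation $f$ acts by the indicator of all colorings. For the identity operation of $b$, we obtain strict orthogonal idempotents $e_\omega$ on $G(b)$, indexed by the colorings $\omega$ of $b$.

\emph{Step 2: the algebra $E$.} By Lemma \ref{lem:H}, the homology of $e_\omega G(b)$ is computed by the summand of the Bar-Natan complex on which $X$ acts at each edge by the value of $\omega$. This summand has one generator for each resolution which joins only edges of equal value.

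Suppose $\omega$ fails to alternate at some crossing. Then either neither smoothing there is allowed, or both are and the saddle between them is an isomorphism. So $e_\omega G(b)$ is contractible. If $\omega$ alternates everywhere there is a single generator, so $e_\omega G(b)$ is a sphere.

For a shell with orientation $o$, put $E(b)=e_oG(b)$. Let an operation with orientation $\lambda$ act by $f_\lambda$. This is an algebra over $\Bor$, and (1) holds. On the generators, $f_\lambda$ is the matrix entry of a surface with one idempotent assigned to each component. This entry is $\pm1$ by Section \ref{sec:BN}, which proves (2).

\emph{Step 3: projecting to $E$.} The projections $e_o$ need not commute strictly with operations, so we first pass to a subalgebra. Call a coloring of a shell \emph{causal} if it either fails to alternate at some in-crossing or alternates at all crossings. Let $G'(b)\subset G(b)$ be the image of the indicator of the causal colorings. The omitted summands are contractible, so $G'\to G$ is an equivalence.

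Let $\lambda$ be a coloring of an operation which is causal on all inner shells and alternates at the in-crossings of the outer shell. By induction along an ordering of the inner balls, $\lambda$ alternates along every double arc. In particular, $G'$ is a $\BB$-subalgebra of $G$.

Now let $f$ be elementary, with orientation $\lambda_0$ restricting to $o$ on the output and to $o_i$ on the inputs. On the $G'(b_i)$, the composite $e_o\circ f$ is the indicator of the colorings which restrict to $o$ and are causal on the inner shells. These alternate along every arc. Every component of $F$ meets the outer shell, so the only such coloring is $\lambda_0$. Thus
\[
e_o\circ f=f_{\lambda_0}\circ(e_{o_1},\dots,e_{o_k})\qquad\text{on the }G'(b_i).
\]
We obtain maps of $\EE$-algebras
\begin{equation}\label{eq:zigzag}
F_{-k(b)}H(b)\longrightarrow F_\infty H(b)\simeq G(b)\stackrel{\simeq}{\longleftarrow}G'(b)\longrightarrow E(b).
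\end{equation}

\emph{Step 4: the composite is an equivalence.} We claim that for any diagram of a $k$-component unlink, the homology of $F_{-k}$ is $\ZZ$ and projects isomorphically to each of the $2^k$ summands of Bar-Natan homology found in Step 2.

For a crossingless diagram, $F_{-k}$ is generated by $1^{\otimes k}=(X+(1-X))^{\otimes k}$, so the claim holds. The summands are the joint eigenspaces for the actions of $X$ at one point on each component. For a Reidemeister move we can choose these points outside the disk of the move. The corresponding filtered equivalence then permutes the summands, so the claim is preserved.

All the spectra in \eqref{eq:zigzag} are finite, so (3) follows from the Whitehead theorem.
\end{proof}

By (1) and (2), $E$ is a map of operads from $\Bor$ to the Picard groupoid of $\Sp$. So it has an inverse $E^{-1}$. Define a filtered algebra over $\Bor$ by
\[
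F_j\cN(b)=F_jH(b)\wedge E(b)^{-1}.
\]
Part (3) gives the following.

\begin{corollary}\label{cor:points}
The $\EE$-algebra $F_{-k(b)}\cN(b)$ is equivalent to the constant algebra $\Sph$. In particular, there is a map of $\EE$-algebras from the one-point algebra to $\Omega^\infty F_{-k(b)}\cN(b)$.
\end{corollary}

\subsection{A bevy of balls}\label{sec:balls}
Let $\pi$ be the projection from $[0,1]^2\times\RR\times[0,\tau]$ to the box $[0,1]^2\times[0,\tau]$. Write $z$ for the forgotten coordinate and $t$ for time.

A point of the box is \emph{regular} for a cobordism $\Sigma$ if, over a neighborhood of it, $\pi|_\Sigma$ is either an embedding or a pair of transverse sheets whose double curve is transverse to the levels of $t$. Other points are \emph{singular}. Points near the boundary of the box are regular.

Call $\Sigma$ \emph{tame} if it has finitely many singular points and is real analytic over a neighborhood of each. Tame cobordisms are closed under concatenation. We use standard facts about subanalytic sets \cite{BiMi,vdD}.

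\begin{lemma}\label{lem:tame}
The inclusion of the tame cobordisms from $T$ to $T'$ into all cobordisms from $T$ to $T'$ is a weak equivalence.
\end{lemma}

\begin{proof}
Take a family of cobordisms over $D^k$ which is tame over $\partial D^k$. We deform it, rel boundary, to a tame family. After rescaling time, write it as a family of embeddings of a fixed analytic surface, all equal on a collar. Such embeddings form an open subset of an affine space. Those which are analytic outside a thinner collar are dense.

Triangulate the open disk, with mesh tending to zero near the boundary. Replace the family by one which is affine on each simplex and has vertices of this analytic kind. If the approximation is good enough, the new family extends continuously by the old boundary values and is linearly homotopic to the old one. Also, its singular points stay away from the collar.

A singular point comes from one of three configurations:
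\begin{itemize}
\item a point where $d\pi$ is not injective;
\item two points with the same image, at which the derivative of $(x,x')\mapsto(\pi x-\pi x',t(x))$ is singular;
\item three points with the same image.
\end{itemize}
These are algebraic conditions on multijets. Their codimensions are $2$, $4$ and $6$, which are the dimensions of the corresponding configuration spaces.

Perturb the vertices by polynomial maps, cut off in the collar. By Sard's theorem, we may assume that over every open simplex the family is transverse to all strata of all $(k+1)$-fold products of these conditions. Then, over each open simplex, the set consisting of a parameter and $k+1$ singular configurations with distinct images has dimension at most $k$.

The singular set of each member of the family is compact and subanalytic. If it were infinite it would contain a curve. Choosing $k+1$ points on the curve would then give a subset of dimension $k+1$, a contradiction.
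\end{proof}

\begin{definition}\label{def:decomp}
A \emph{decomposition} of $\Sigma$ is a finite set of disjoint closed round balls in the interior of the box, with the following properties.
\begin{enumerate}
\item The interiors of the balls contain all the singular points.
\item The boundary spheres are transverse to the sheets and the double curves.
\item Over each ball, $\Sigma$ is a union of disks, and their boundary is an unlink in $S^2\times\RR\subset S^3$.
\item The double arcs outside the balls, directed by $t$, form no directed cycle through the balls.
\end{enumerate}
One decomposition \emph{refines} another if each of its balls either equals a ball of the other or lies in the interior of one.
\end{definition}

These conditions are open in $\Sigma$ and in the balls.

\begin{lemma}\label{lem:small}
If $\Sigma$ is tame, then sufficiently small balls centered at its singular points form a decomposition.
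\end{lemma}

\begin{proof}
Let $p$ be singular. By analyticity and compactness, $\Sigma$ has finitely many points $(p,z_i)$ over $p$. Let $\Sigma_i$ be the germ of $\Sigma$ at $(p,z_i)$, and put $\rho=|\pi(\cdot)-p|^2$.

The function $\rho$ has an isolated zero on $\Sigma_i$. By curve selection, it has no small positive critical values on $\Sigma_i$ or on the double curves. This gives (2), and shows that $\Sigma_i\cap\{\rho\le r^2\}$ is a disk for small $r$. Let $\kappa_i$ be its boundary. The knots $\kappa_i$ lie in disjoint $z$-slabs, so for (3) it suffices to show that each is trivial.

By the \L ojasiewicz inequality, $(z-z_i)^{2l}\le\rho$ on $\Sigma_i$ for some $l$. Let $\psi=\max(\rho,(z-z_i)^{2l})$. The set $\{\psi\le r^2\}$ is the product of a ball and an interval, and it meets $\Sigma_i$ in the disk above. By subanalytic triviality of $\psi$ over a small interval $(0,r^2]$, the complement of $\Sigma_i$ in this set is $(S^3\setminus\kappa_i)\times(0,r^2]$, compatibly with $\psi$.

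These sets form a neighborhood basis of $(p,z_i)$. So do small round $4$-balls, in which the complement of the smooth surface $\Sigma_i$ is a homotopy circle. Hence $\pi_1(S^3\setminus\kappa_i)\cong\ZZ$, and $\kappa_i$ is trivial.

Finally, $t$ is strictly monotone on the double curves between singular points. So each arc joining two small balls runs from a center with smaller $t$ to a center with larger $t$. This gives (4).
\end{proof}

Let $\cD(T,T')$ be the topological poset of tame cobordisms from $T$ to $T'$ with a decomposition, ordered by refinement. In its space of morphisms, the two alternatives in the definition of refinement lie in different components. The following argument is of a standard type; compare \cite{GRW}.

\begin{lemma}\label{lem:poset}
The forgetful map from the classifying space $|\cD(T,T')|$ to the space of tame cobordisms is a weak equivalence.
\end{lemma}

\begin{proof}
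We use semi-simplicial nerves. Let $\cD^\delta$ be the same poset, with the systems of balls given the discrete topology. By openness, the map from $|\cD^\delta|$ to the tame cobordisms is a Serre microfibration \cite[\S2]{GRW}. By Lemma \ref{lem:small}, any finitely many decompositions of a tame cobordism have a common refinement lying in their interiors. So the fibers are contractible, and the map is a weak equivalence \cite[\S2]{GRW}.

Now form the bi-semi-simplicial space of pairs consisting of a chain in $\cD$ and a chain in $\cD^\delta$ lying in the interior of its finest term. By the same argument, its realization maps to $|\cD|$ by a weak equivalence. Sliding along the concatenated chain shows that this map is homotopic to one factoring through $|\cD^\delta|$. So $|\cD^\delta|\to|\cD|$ is surjective on homotopy groups, and the lemma follows.
\end{proof}

\subsection{The functor}\label{sec:functor}
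A decomposition of $\Sigma\colon T\to T'$ determines an operation with output $\langle T,T'\rangle$. The manifold $M$ is the box with the balls removed, and $F$ is the part of $\Sigma$ over $M$. The double arcs are directed by $t$, and take their signs and smoothings from the time slices.

Checkerboard color the complement of $\pi(F)$ in $M$, with the front face of the box white. Give a region the value $1$ if its orientation is the boundary orientation of the black side. This orients the operation, and the resulting orientation of $\langle T,T'\rangle$ depends only on $T$ and $T'$.

The link of an inner shell is the part of $\Sigma$ over the corresponding sphere. So the inner shells are elementary by Definition \ref{def:decomp}(3). For the same reason, a refinement determines an elementary operation inside each ball of the coarser decomposition. The filtration indices add up correctly, since
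\[
-\sum_ik(b_i)-\chi(F)=-\chi(\Sigma).
\]

\begin{proof}[Proof of Theorem \ref{thm:coherent}]
Vertical stacking makes the spaces
\[
\coprod_j\Omega^\infty F_j\cN\langle T,T'\rangle
\]
the morphism spaces of an $\infty$-category $\cN(m,n)$. We construct functors from $\Cob(m,n)$ to $\cN(m,n)$, and from $\cN(m,n)$ to bimodules.

Concatenation makes the posets $\cD(T,T')$ the morphism objects of a non-unital category. Let $\mathcal G$ be the Grothendieck construction of its nerve. An object of $\mathcal G$ is a composable string of decomposed cobordisms. A morphism discards some initial and final terms, concatenates some consecutive terms, and coarsens the decompositions.

Send a string to the list of shells of its balls, with filtration indices $-k(b)$. This is a functor $s\colon\mathcal G\to\EE^\otimes$. Send the string instead to the list of its outer shells, with indices $-\chi(\Sigma)$. This is a functor $s'$ to the filtered version of $(\Bor)^\otimes$. The operations determined by the decompositions form a natural transformation $s\to s'$. All of this is defined on continuous families, because by transversality and isotopy extension the pairs $(M,F)$ vary in locally trivial families.

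The algebra $\Omega^\infty\cN$ is classified by a left fibration over the filtered version of $(\Bor)^\otimes$. Corollary \ref{cor:points} gives a lift of $s$ to this fibration. Since it is a left fibration, the lift extends uniquely along $s\to s'$ to a lift of $s'$.

The functor $s'$ depends only on the string of diagrams and the Euler characteristics. So a lift of $s'$ is a map of semi-simplicial spaces, from the nerve of the category with morphism spaces $|\cD(T,T')|$ to the nerve of $\cN(m,n)$. By Lemmas \ref{lem:tame} and \ref{lem:poset}, the source is equivalent to the nerve of $\Cob(m,n)$. A product cobordism with the empty decomposition gives the unit operation, so it is sent to an identity. Thus we have a functor $\Cob(m,n)\to\cN(m,n)$.

Choose a crossingless diagram $T_*$ with the given oriented endpoints, for instance the oriented resolution of any diagram. By Proposition \ref{prop:E}, $E\langle T_*,T\rangle$ is a sphere of dimension $N_+(T)$. So we may take
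\begin{equation}\label{eq:normalize}
\fX(T)(a,a')=H([aT\overline{a'}])\{n\}\wedge E\langle T_*,T\rangle^{-1}.
\end{equation}
The category with morphisms $H\langle T,T'\rangle$ acts on the first factor by bimodule maps (Section \ref{sec:bimod}). The category with morphisms $E\langle T,T'\rangle^{-1}$ acts on the second factor by vertical stacking. So $\cN(m,n)$ acts on the $\fX(T)$ by bimodule maps. A point of $F_j\cN$ acts with degree $j+m+n$, so $\Sigma$ acts with degree $m+n-\chi(\Sigma)$.

To identify the maps on homology, it suffices to consider elementary movies. A planar isotopy, birth, death or saddle admits the empty decomposition. By Lemma \ref{lem:H}, its map is the usual one, multiplied by a generator of the homology of $E^{-1}$.

For a Reidemeister move, take a decomposition inside the cylinder over the disk of the move. The boundary of this cylinder is an elementary shell $b$, and the operation from the balls to $b$ is elementary. So our map is the extension by the identity of a generator of $H_*F_{-k(b)}\cN(b)\cong\ZZ$. This is the group of homotopy classes of degree $0$ maps between the two local complexes. Bar-Natan's map is invertible, so it is also a generator.
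\end{proof}

\section{Gluing}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
Placing boxes side by side gives operations
\begin{align*}
[aT_1\overline{a'}],\ [a'T_2\overline{a''}]&\longrightarrow[aT_1T_2\overline{a''}],\\
\langle T_1,T_1'\rangle,\ \langle T_2,T_2'\rangle&\longrightarrow\langle T_1T_2,T_1'T_2'\rangle.
\end{align*}
They commute coherently with those of Section \ref{sec:bimod}, again by contractibility of the spaces of packings. The second is an oriented operation. So it defines a functor $\cN(m,n)\times\cN(n,p)\to\cN(m,p)$.

Use $T_{1*}T_{2*}$ as the base diagram in \eqref{eq:normalize} for the glued tangles. A different base diagram would change the functor only by smashing with a fixed $0$-sphere. The first operation, together with the second applied to $E^{-1}$, then gives a map
\begin{equation}\label{eq:glue}
\fX(T_1)\otimes^{\mathbb L}_{\fH^n}\fX(T_2)\longrightarrow\fX(T_1T_2)
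\end{equation}
which is natural on $\cN(m,n)\times\cN(n,p)$. On associated graded objects it is the gluing map of \cite[\S5]{LLS}, by Proposition \ref{prop:A}(3), so it is an equivalence there. The filtration of $\fH^n$ is non-negative and those of the bimodules are bounded below. Hence \eqref{eq:glue} is a filtered equivalence.

It remains to see that the square
\[
\begin{array}{ccc}
\Cob(m,n)\times\Cob(n,p)&\longrightarrow&\Cob(m,p)\\
\downarrow&&\downarrow\\
\cN(m,n)\times\cN(n,p)&\longrightarrow&\cN(m,p)
\end{array}
\]
commutes. Model the top left corner by pairs of decomposed cobordisms of equal length, and repeat the construction of Section \ref{sec:functor} for strings of such pairs. Place the two boxes side by side without rescaling, so that the union of two decompositions is a decomposition of the glued cobordism.

We now have functors $s\to s'\to s''$. They list, respectively, the shells of the balls, the two outer shells of each pair, and the outer shell of each glued cobordism. Extending the lift of $s$ first to $s'$ and then to $s''$ gives one composite in the square. Extending it directly to $s''$ gives the other. Extensions in a left fibration are unique, so the two agree.
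\end{proof}

\section{Some consequences and an example}\label{sec:apps}

\subsection{Families}

\begin{corollary}
\begin{enumerate}
\item The bimodules $\mathscr X(T)$ of \cite{LLS} extend to a functor of $\infty$-categories on $\Cob(m,n)$, compatible with gluing. In particular, an isotopy class of oriented cobordisms induces a homotopy class of maps with no sign ambiguity.
\item The same holds for Khovanov's and Bar-Natan's complexes of bimodules over $\ZZ$, with values in the derived $\infty$-category.
\item All of these invariants form local systems on the space of oriented tangles.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1) and (2), apply the associated graded and singular chain functors to Theorems \ref{thm:coherent} and \ref{thm:gluing}. For (3), the diagrams meet every component of the space of tangles. Taking traces of isotopies therefore gives a functor from the fundamental $\infty$-groupoid of that space to $\Cob(m,n)$.
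\end{proof}

\subsection{Sano's conjectures}

\begin{corollary}
For an oriented link $L$, the filtered spectrum $\fX(L)$ is a link invariant. It refines the filtered Bar-Natan complex, and $F_j\fX(L)/F_{j-2}\fX(L)$ is the Khovanov spectrum in quantum grading $j$, for $j$ congruent modulo $2$ to the number of components of $L$. Its underlying spectrum is a wedge of spheres, one for each orientation of $L$.
\end{corollary}

\begin{proof}
The last statement is Step 2 in the proof of Proposition \ref{prop:E}. The rest follows from Theorems \ref{thm:filtered} and \ref{thm:coherent}.
\end{proof}

Sano's spectrum is also the wedge of these spheres \cite[Theorem 2]{SanoBN}. He uses cohomology where we use homology, which amounts to replacing $L$ by its mirror. So, up to stable equivalence, this is the filtration predicted by \cite[Conjectures 1 and 2]{SanoBN}.

\subsection{A loop of tori}
The higher part of the functor is nontrivial already for closed surfaces.

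\begin{example}
Since $\fX(\emptyset)=\Sph$, Theorem \ref{thm:coherent} gives a map from the space of oriented tori in $\RR^4$ to $\Omega^\infty\Sph$. Take a torus of revolution in the hyperplane $z=0$. Rotate it through the angle $\pi$ about an axis lying in the plane of its core circle and passing through its center. This is a loop of oriented tori, each admitting the empty decomposition.

The rotation acts by $-1$ on $H_1$, so it exchanges the two components of $\{Q\ge0\}\setminus0$. Thus $H$ takes the loop to a transposition of a two-element set, based at $2\in\pi_0\Sph$. A transposition represents the Hopf class $\eta\in\pi_1\Sph$. The normalization by $E^{-1}$ multiplies this by a loop of units, which changes the class by an element of $2\pi_1\Sph=0$. So the loop is sent to $\eta\ne0$.
\end{example}

\end{document}
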